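# Algebraic closures without ultrafilters

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Boolean prime ideal theorem implies that every field has an algebraic closure, unique up to isomorphism. We show that the converse fails. Existence and uniqueness of algebraic closures are consistent with ZF + DC + "every ultrafilter on every set is principal". We also show that neither of existence and uniqueness implies the other in ZF, and that their conjunction is equivalent to a compactness principle for finite torsors.

## 1. Introduction

Consider the two halves of Steinitz's theorem.

- **Ex:** every field has an algebraic closure.
- **Un:** any two algebraic closures of a field $K$ are isomorphic over $K$.

They correspond to Forms 69 and 233 of Howard and Rubin [HR].

**Previous results.** Läuchli [La] showed that both statements can fail in set theory with atoms. Pincus [Pi] showed that Ex can fail in ZF, and Hodges [Ho] showed that Un can fail in ZF, even for $\mathbb Q$. Both follow from the Boolean prime ideal theorem BPI, which is equivalent to the ultrafilter lemma; see Banaschewski [Ba].

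Whether Ex, or Ex + Un, implies BPI is a well-known question (see [Y]), which to my knowledge has remained open. The countable analogue has a positive answer: over $\mathsf{RCA}_0$, uniqueness of algebraic closures is equivalent to weak König's lemma [FSS]. In the other direction, Kátay, Tóth and Vidnyánszky [KTV] separated BPI from compactness for certain fixed finite constraint templates, such as linear equations over a fixed finite field. Algebraic closures involve all finite groups at once.

**New results.** A *diffuse measure* on a set $X$ is a finitely additive probability measure on $\mathcal P(X)$ that vanishes on singletons. All consistency statements are relative to the consistency of ZF.

**Theorem A.** *The theory ZF + DC + Ex + Un + "no set carries a diffuse measure" is consistent.*

Thus Ex + Un implies neither BPI, nor the Hahn–Banach theorem, nor the existence of a nonprincipal ultrafilter on any set.

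A *heap* is a set with a ternary operation $[x,y,z]$ that is isomorphic to a group with the operation $xy^{-1}z$. A *thread* of an inverse system is a point of its inverse limit. The torsor principle is the following statement.

- **TP:** every inverse system of finite heaps and homomorphisms, over a directed index set, has a thread.

**Theorem B (ZF).** *The following are equivalent.*

1. *Ex + Un.*
2. *Any two splitting fields of a set of polynomials over a field $K$ are isomorphic over $K$.*
3. *TP.*

**Theorem C.** *ZF + DC + Ex is consistent with the failure of both Un and choice for well-ordered families of pairs.*

**Theorem D.** *ZF + Un + ¬Ex is consistent.*

Hence the only implications among BPI, Ex + Un, Ex and Un are the previously known ones. In Theorems A and C, the construction gives $\mathrm{DC}_\lambda$ for any prescribed cardinal $\lambda$ of the ground model, and preserves cardinals. The version of Theorem D with atoms is due to Pincus; see [HR].

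**Method.** Zapletal [Z1] proposed deriving fragments of choice from natural properties of group actions. We do this for a free group acting on an orbit of generic filters.

- The tree structure of the orbit gives existence of algebraic closures.
- A noncommutative mean on the orbit gives uniqueness.
- Recurrence of the action excludes diffuse measures.

The central point is that the mean can be added by forcing without destroying recurrence. Averaging solutions to make them definable is an idea found in Pincus–Solovay [PS] and, with ultrafilter limits, in Zapletal [Z2]. We use standard facts about forcing and ordinal definability from [J].

## 2. The exact strength of Steinitz's theorem

We use the following elementary facts about heaps.

- A nonempty subset of a group that is closed under $xy^{-1}z$ is a coset of a subgroup, and hence a heap.
- The fibres of a surjective homomorphism of finite heaps have equal size.
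- For a heap $T$, the maps $x\mapsto[a,b,x]$ form a group $\Lambda(T)$ acting simply transitively on $T$. A homomorphism $T\to T'$ is equivariant along an induced homomorphism $\Lambda(T)\to\Lambda(T')$.

This section proves Theorem B. We work in ZF, where the Galois theory of finite extensions is available.

### (1) implies (2)

Take algebraic closures of the two splitting fields. Both are algebraic closures of $K$. A $K$-isomorphism between them carries one splitting field onto the other.

### (2) implies (3)

We twist Waterhouse's construction [Wa]. Let $(T_i,p_{ji})$ be an inverse system of finite heaps, and put $\Lambda_i=\Lambda(T_i)$. The group $\Lambda_i$ acts faithfully on
$$F_i=\mathbb Q(x_{k,g}:k\le i,\ g\in\Lambda_k)$$
by left translation of the indices $g$. Let $K_i$ be the fixed field. By Artin's theorem, $F_i/K_i$ is Galois with group $\Lambda_i$.

Let $F_i'$ be the $K_i$-algebra of equivariant maps $T_i\to F_i$. Evaluation at any $t\in T_i$ is a $K_i$-isomorphism $\mathrm{ev}_t:F_i'\to F_i$. Since $\mathrm{ev}_{gt}=g\circ\mathrm{ev}_t$, every such isomorphism is evaluation at a unique point.

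For $i\le j$ we have $K_i\subseteq K_j$ and $F_i\subseteq F_j$, and $u\mapsto u\circ p_{ji}$ embeds $F_i'$ in $F_j'$. Let $K,F,F'$ be the direct limits. Both $F$ and $F'$ are splitting fields over $K$ of the same set: the minimal polynomials over $K_i$ of the elements of $F_i$, for all $i$.

By (2) there is a $K$-isomorphism $F'\to F$. It maps $F_i'$ onto $F_i$, so it restricts to $\mathrm{ev}_{t_i}$ for a unique $t_i\in T_i$. Uniqueness gives $p_{ji}(t_j)=t_i$, so $(t_i)$ is a thread.

### (3) implies Un

Let $\Omega,\Omega'$ be algebraic closures of $K$. For monic $f\in K[X]$, let $T_f$ be the set of $K$-isomorphisms from the splitting field of $f$ in $\Omega$ to that in $\Omega'$. This is a finite heap under $\varphi\psi^{-1}\chi$. Order the polynomials by divisibility and use restriction maps. The union of a thread is a $K$-isomorphism $\Omega\to\Omega'$.

### (3) implies Ex

First, TP gives *simultaneous* threads for any set-indexed family of systems $(T^\lambda_i)_{i\in I_\lambda}$. To see this, apply it to the products $\prod_{\lambda\in\operatorname{dom}s}T^\lambda_{s(\lambda)}$, indexed by the finite partial functions $s$ with $s(\lambda)\in I_\lambda$.

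We describe two ways of extending a field $K$.

**The abelian step.** Consider all monic irreducible $f$ such that $K_f=K[X]/(f)$ is an abelian Galois extension of $K$. For a finite set $F$ of these polynomials, the abelian group $\prod_{f\in F}\operatorname{Gal}(K_f/K)$ acts transitively on the maximal ideals of $\bigotimes_{f\in F}K_f$.

A transitive set for an abelian group is canonically a heap, by $[gy,y,z]=gz$. Restriction of maximal ideals is equivariant, so it is a heap homomorphism. A thread of this system gives a maximal ideal of $\bigotimes_fK_f$. The quotient is an algebraic extension of $K$ in which every finite abelian extension of $K$ embeds.

**The nonabelian step.** This step needs no choice. Suppose $F/K$ is finite Galois with nonabelian simple group $S$. Let $p$ be the least prime dividing $|S|$, and let $E$ be the fixed field of the normalizer of a Sylow $p$-subgroup. Call the extensions isomorphic to such an $E$ *special*.

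These normalizers are proper, self-normalizing and conjugate to each other. Therefore $E\ne K$, the group $\operatorname{Aut}(E/K)$ is trivial, and $F$ determines $E$ up to isomorphism.

Isomorphic special extensions are thus uniquely isomorphic. Each isomorphism class has a canonical representative, obtained by identifying all the fields $K[X]/(f)$ in the class along these unique isomorphisms. Let $K^\sharp$ be the tensor product over $K$ of the representatives.

Finitely many distinct Galois extensions with nonabelian simple groups, inside a common field, are linearly disjoint. This follows by induction, because the maximal normal subgroups of a finite product of nonabelian simple groups are the kernels of the projections. Hence $K^\sharp$ is a field. It is algebraic over $K$, and every special extension embeds in it.

**Iteration.** Starting with $K$, alternate the two steps. The fields obtainable in finitely many steps, using all possible threads, form a set. Choose threads for the abelian steps of all these fields simultaneously. This determines a tower $K=K_0\subseteq K_1\subseteq\cdots$, with direct limit $K_\infty$.

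Let $f\in K_\infty[X]$ be separable, and fix a splitting field of $f$ over $K_\infty$. For large $n$, let $F_n$ be the subfield generated over $K_n$ by the roots of $f$. The degrees $[F_n:K_n]$ are nonincreasing, so they are eventually constant. From that point on, the groups $\operatorname{Gal}(F_n/K_n)$ are all isomorphic and $F_n\cap K_{n+1}=K_n$.

Suppose this group is nontrivial. It has a simple quotient. So for large $n$ of the appropriate parity, some field $E$ with $K_n\subsetneq E\subseteq F_n$ embeds in $K_{n+1}$ over $K_n$. By normality the image lies in $F_n$, a contradiction.

Thus $K_\infty$ is separably closed. In characteristic zero it is an algebraic closure of $K$. In positive characteristic, take its direct limit along the Frobenius map. This proves Theorem B. ∎

## 3. An orbit of generic filters

### The forcing

Work in $L$ and fix a regular uncountable cardinal $\kappa$. Let $\Gamma$ be the free group on generators $a_\xi,b_\xi$ for $\xi<\kappa$. We say that $a_\xi$ and $b_\xi$ have *index* $\xi$.

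Let $\Gamma_\alpha$ be generated by the generators of index less than $\alpha$, and let $\Phi_\xi=\langle a_\xi,b_\xi\rangle$. Let
$$\pi_\alpha:\Gamma\to\Gamma_\alpha,\qquad \rho_\xi:\Gamma\to\Phi_\xi$$
be the retractions that kill the other generators.

A condition in $Q_\xi$ is a triple $(E,n,f)$, where $E\subseteq\Gamma_{\xi+1}$ is finite, $n<\omega$, and $f:E\times n\to\Phi_\xi$. Put $(E',n',f')\le(E,n,f)$ if $E'\supseteq E$, $n'\ge n$, $f'\supseteq f$, and
$$f'(\cdot,k)\text{ is constant on }E\quad\text{whenever } n\le k<n'.$$
The generic object is a function $\Gamma_{\xi+1}\times\omega\to\Phi_\xi$, any two of whose rows eventually agree.

The group $\Gamma$ acts on $Q_\xi$ by automorphisms. An element $\gamma$ sends $(E,n,f)$ to $(\pi_{\xi+1}(\gamma)E,n,f^\gamma)$, where
$$f^\gamma(\pi_{\xi+1}(\gamma)x,k)=\rho_\xi(\gamma)f(x,k).$$

Let $P_\alpha$ be the finite support product of the $Q_\xi$ for $\xi<\alpha$, with the diagonal action, and let $P=P_\kappa$. Two conditions are compatible if, at each common coordinate, they have the same $n$ and their functions agree on the common domain. Since each $\Phi_\xi$ is countable, the $\Delta$-system lemma shows that $P$ is ccc.

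Let $G$ be $P$-generic over $L$. Put
$$O=\{\gamma G:\gamma\in\Gamma\},\qquad h|\alpha=h\cap P_\alpha,\qquad O_\alpha=\{h|\alpha:h\in O\}.$$
Every $h\in O$ is generic, with $L[h]=L[G]$ and $\Gamma h=O$. Let $y^h_\xi(k)$ be the value at $(1,k)$ of the $\xi$-th generic function of $h$.

**Lemma 3.1.**

1. *For $h\in O$, we have $(\gamma h)|\alpha=h|\alpha$ if and only if $\pi_\alpha(\gamma)=1$. Thus $\Gamma$ acts simply transitively on $O$, and $\Gamma_\alpha$ acts simply transitively on $O_\alpha$.*
2. *$y^{\gamma h}_\xi(k)=\rho_\xi(\gamma)\,y^h_\xi(k)$ for all but finitely many $k$.*
3. *Suppose $G\in Z\subseteq O$, where $Z$ is ordinal definable from $O$ in $L[G]$. For every generator $s$, there are infinitely many odd $j$ with $s^jG\in Z$.*

*Proof.* (1) The action on $P_\alpha$ factors through $\pi_\alpha$. Conversely, if $\pi_\alpha(\gamma)\ne1$, choose $\xi<\alpha$ with $\delta=\pi_{\xi+1}(\gamma)\ne1$. Any condition can be extended at coordinate $\xi$ by two fresh points $x,\delta x$ with $f(\delta x,0)\ne\rho_\xi(\gamma)f(x,0)$. So $h$ and $\gamma h$ differ at coordinate $\xi$.

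(2) The rows indexed by $1$ and $\pi_{\xi+1}(\gamma)^{-1}$ eventually agree.

(3) Choose $p\in G$ forcing that the generic filter satisfies the definition of $Z$, with its own orbit as the parameter. Then every $h\in O$ containing $p$ belongs to $Z$.

Let $q\le p$. At coordinates below the index of $s$, the action of $s$ is trivial. At each other coordinate of $q$, the finite sets $E$ and $s^{-j}E$ are disjoint for large $j$. So $q$ is compatible with $s^{-j}q$, and hence with $s^{-j}p$, for all large $j$. By genericity, $s^{-j}p\in G$ for infinitely many odd $j$. For these $j$ we have $p\in s^jG$. ∎

### The inner models

Let $M$ be $L[G]$ or a ccc extension of it, and fix a parameter $z\in M$. Through Section 5, *definable* means definable in $M$ from $O$, $z$ and ordinals. All elements of $L$ are definable.

For $\alpha<\kappa$, let $D_\alpha$ be the class of sets definable from $G|\alpha$. Any two members of $O_\alpha$ are translates by an element of $\Gamma\in L$. Hence any of them can replace $G|\alpha$, and the relation $x\in D_\alpha$ is definable. Put
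$$D=\bigcup_{\alpha<\kappa}D_\alpha,\qquad N=N(M,z)=\{x:\operatorname{trcl}(\{x\})\subseteq D\}.$$
A set definable from finitely many members of $D$ is in $D$. A subset of $N$ that belongs to $D$ belongs to $N$.

The *level* of $x\in D$ is the least $\alpha$ with $x\in D_\alpha$. Each $h\in O$ uniformly defines a well-ordering $<_h$ of $D$: first compare levels, and within level $\alpha$ use the canonical enumeration of the sets definable from $h|\alpha$. We record that

> $(\ast)$ $D_\alpha$ is an initial segment of $<_h$, and the order on it depends only on $h|\alpha$.

**Lemma 3.2.** *$N$ is a transitive model of ZF and of $\mathrm{DC}_\lambda$ for all $\lambda<\kappa$. There is a definable injection $D\to N$.*

*Proof.* The class $N$ is transitive and closed under the Gödel operations. Each $N\cap V_\theta$ is definable and so belongs to $N$. Therefore $N\models\mathrm{ZF}$ by [J, Theorem 13.9].

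Given an instance of $\mathrm{DC}_\lambda$ in $N$, build a sequence in $M$ by always taking the $<_G$-least permitted next term. By regularity of $\kappa$, the terms chosen before any stage $\xi\le\lambda$ lie in a single $D_\beta$. By $(\ast)$, the sequence up to $\xi$ is definable from the instance and $G|\beta$, so it is in $N$. The recursion therefore continues to $\lambda$, and its result is in $N$.

For the injection, send $x$ of level $\alpha$ to
$$\{(u,\eta):u\in O_\alpha,\ x\text{ is the }\eta\text{-th set definable from }u\}.$$
This set determines $x$ and is definable from $x$. It is contained in $N$ because $O_\alpha\subseteq N$. ∎

## 4. Proof of Theorem A

### 4.1. Adding a mean

Let $\mathcal H$ be the set of heaps in $V_\omega$. For a model $W$ containing $O$, let $\mathcal U^W$ be the set of functions $u:O\to T$ in $W$ with $T\in\mathcal H$. The codomain $T$ is part of the data.

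A *mean* on $\mathcal U^W$ assigns to each $u:O\to T$ an element $\mu(u)\in T$ so that
$$\mu(\theta\circ u)=\theta(\mu(u))\quad\text{for every homomorphism }\theta:T\to T'.\tag{1}$$
The mean need not belong to $W$. Evaluation at a point of $O$ is a mean, and means are closed under the pointwise heap operation.

Over $L[G]$, we define a finite support iteration $(R_\xi,\dot S_\xi)$ of length $\kappa^+$, with intermediate models $W_\xi$. Stage $\xi$ adds a mean $\mu_\xi$ on $\mathcal U^{W_\xi}$ extending $\mu_{<\xi}=\bigcup_{\eta<\xi}\mu_\eta$.

In $W_\xi$, let $C_\xi$ be the set of all means on $\mathcal U^{W_\xi}$ that extend $\mu_{<\xi}$. It is closed under the pointwise heap operation.

**Lemma 4.1.** *$C_\xi$ is nonempty.*

*Proof.* The means form a nonempty closed subset of a product of finite sets. By compactness, it suffices to find a mean agreeing with $\mu_{<\xi}$ on finitely many given functions $u_1,\dots,u_n$.

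Let $u=(u_1,\dots,u_n)$. Applying (1) to the projections shows that $\mu_{<\xi}(u)$ has coordinates $\mu_{<\xi}(u_i)$. Applying (1) to an inclusion shows that $\mu_{<\xi}(u)$ lies in the subheap generated by the range of $u$. It therefore equals $t(u(h_1),\dots,u(h_m))$ for some heap term $t$ and some $h_1,\dots,h_m\in O$. The mean $v\mapsto t(v(h_1),\dots,v(h_m))$ is as required. ∎

Let $S_\xi$ consist of the restrictions of members of $C_\xi$ to finite domains, ordered by reverse inclusion. Every condition extends to any larger finite domain. Each instance of (1) involves only two functions. So the union of the generic filter is a mean $\mu_\xi$ on $\mathcal U^{W_\xi}$ extending $\mu_{<\xi}$.

For $q\in S_\xi$ with domain $d$, define its *weight* by
$$w(q)=\frac1{|\{\nu{\restriction}d:\nu\in C_\xi\}|}.$$
Call a condition $r$ of the iteration *determined* if, for each $\eta$ in its finite domain, $r{\restriction}\eta$ decides the weight of $r(\eta)$. Let $w(r)>0$ be the product of these weights.

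Determined conditions are dense, by induction on the length of the iteration. At a successor step, first decide the last weight and then apply the induction hypothesis to the initial part.

The next lemma bounds intersection numbers in the sense of Kelley [Ke]. It is where the equal fibres of heap homomorphisms are used.

**Lemma 4.2.** *Given determined $r_1,\dots,r_k\in R_\xi$ and rationals $c_i\ge0$, there is $r\in R_\xi$ with*
$$\sum_{i:\ r\le r_i}c_i\ \ge\ \sum_i c_iw(r_i).$$

*Proof.* First consider conditions $q_1,\dots,q_k$ in a single $S_\eta$. Let $d$ be the union of their domains, and choose $q$ uniformly at random among the conditions with domain $d$. Restriction to the conditions with domain $\operatorname{dom}q_i$ is a surjective homomorphism of finite heaps. Thus $q\le q_i$ has probability $w(q_i)$. Taking expectations proves the analogous inequality for $S_\eta$.

Now use induction on $\xi$. The case $\xi=0$ is trivial, and limit cases follow from finiteness of supports.

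Let $\xi=\eta+1$. Let $\varepsilon_i$ be the decided weight of $r_i(\eta)$, treating a missing coordinate as the empty condition, of weight $1$. Apply the induction hypothesis to the conditions $r_i{\restriction}\eta$ with coefficients $c_i\varepsilon_i$. We get $r'\in R_\eta$ such that $J=\{i:r'\le r_i{\restriction}\eta\}$ satisfies
$$\sum_{i\in J}c_i\varepsilon_i\ge\sum_i c_iw(r_i).$$

By the first paragraph, $r'$ forces that for some $J'\subseteq J$ with $\sum_{J'}c_i\ge\sum_Jc_i\varepsilon_i$, the conditions $r_i(\eta)$ for $i\in J'$ have a common extension. Strengthen $r'$ to decide $J'$, and append a name for that extension. ∎

In particular, an antichain of determined conditions of weight at least $\varepsilon$ has size at most $1/\varepsilon$. So $R=R_{\kappa^+}$ is ccc.

Let $H$ be $R$-generic over $L[G]$, and put
$$M=L[G][H],\qquad \mu=\bigcup_{\xi<\kappa^+}\mu_\xi,\qquad N=N(M,\mu).$$
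Since $|O|=\kappa$ and $R$ is ccc, every member of $\mathcal U^M$ appears at an intermediate stage. Thus $\mu$ is a mean on all of $\mathcal U^M$.

The definition of the iteration made no choices, provided we use all names of suitably bounded rank. Consequently **$R$, $w$ and the canonical name for $\mu$ are ordinal definable from $O$ in $L[G]$.**

### 4.2. The torsor principle holds

Extend $\mu$ to functions from $O$ into arbitrary finite heaps by transport along an isomorphism with a member of $\mathcal H$. By (1), the result does not depend on the isomorphism, and (1) continues to hold.

Let $(T_i,p_{ji})\in N$ be an inverse system of finite heaps. In $M$, its threads form a nonempty compact set. For $h\in O$, let $t^h$ be the lexicographically least thread, using $<_h$ on the index set and on each $T_i$. Define
$$t_i=\mu(h\mapsto t^h_i).$$
By (1), $p_{ji}(t_j)=t_i$. The thread $(t_i)$ is definable from the system, so it belongs to $N$.

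Thus $N\models\mathrm{TP}$. By Theorem B, $N\models\mathrm{Ex}+\mathrm{Un}$.

### 4.3. Recurrence survives

**Lemma 4.3.** *Suppose $G\in Y\subseteq O$, where $Y$ is definable in $M$ from $O$, $\mu$ and ordinals. For every generator $s$, there are infinitely many integers $j$ with $s^jG\in Y$.*

*Proof.* Suppose there are exactly $n$ such integers, with $n$ finite. Let $\dot Y$ be the name given by the definition of $Y$. For $h\in O$, let $\psi(h)$ be the statement

> $h\in\dot Y$, and exactly $n$ integers $j$ satisfy $s^jh\in\dot Y$.

Some determined condition forces $\psi(G)$. Let $\varepsilon$ be its weight. In $L[G]$, put
$$Z=\{h\in O:\text{some determined }r\text{ with }w(r)\ge\varepsilon\text{ forces }\psi(h)\}.$$
This set contains $G$ and is ordinal definable from $O$ in $L[G]$.

By Lemma 3.1(3), there are distinct $j_1,\dots,j_k$ with $k\varepsilon>n$ and $s^{j_i}G\in Z$ for all $i$. Choose witnessing conditions $r_i$. By Lemma 4.2 with all $c_i=1$, some $r$ extends more than $n$ of them.

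Then $r$ forces that $\dot Y$ meets the $\langle s\rangle$-orbit of $G$ in more than $n$ points. It also forces that there are exactly $n$ such points. This is a contradiction. ∎

### 4.4. There are no diffuse measures

**On $\omega$.** Suppose $m$ is a diffuse measure on $\omega$ in $N$. Write $m=t(G|\alpha)$, where $t$ is a definable function and $\alpha<\kappa$. For $h\in O$ and $B\subseteq\Phi_\alpha$ in $L$, put
$$X(h,B)=\{k:y^h_\alpha(k)\in B\}.$$
This set is definable from $h|(\alpha+1)$, so it is in $N$.

For $s\in\{a_\alpha,b_\alpha\}$, let $B_s$ be the set of reduced words in $\Phi_\alpha$ that do not begin with $s$ or $s^{-1}$. The two sets $B_s$ cover $\Phi_\alpha$, so we may fix $s$ with $m(X(G,B_s))\ge\frac12$. The set
$$Y=\{h\in O: t(h|\alpha)\text{ assigns to }X(h,B_s)\text{ a value}\ge\tfrac12\}$$
is definable and contains $G$.

We have $(s^jG)|\alpha=G|\alpha$. By Lemma 3.1(2), the sets $X(s^jG,B_s)$ and $X(G,s^{-j}B_s)$ differ by a finite set. Therefore
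$$s^jG\in Y\iff m(X(G,s^{-j}B_s))\ge\tfrac12.$$
The sets $s^{-j}B_s$ are pairwise disjoint, so this holds for at most two $j$. That contradicts Lemma 4.3.

**On ordinals.** The remaining reductions are similar to those of Blass [Bl]. Suppose $m$ is a diffuse measure on an ordinal $\theta$ in $N$.

Then $m$ is countably additive in $N$. Otherwise there is a partition $(X_n)_{n<\omega}$ of $\theta$ with $\sum_n m(X_n)<1$, and
$$B\mapsto m\Big(\bigcup_{n\in B}X_n\Big)-\sum_{n\in B}m(X_n)$$
normalizes to a diffuse measure on $\omega$.

Choose $\alpha$ with $m\in D_\alpha$. The sets hereditarily in $D_\alpha$ form an inner model $W\subseteq N$ of ZFC. It contains the restriction of $m$ to $\mathcal P(\theta)\cap W$, which is a countably additive diffuse measure in $W$.

By theorems of Ulam and Solovay [So], such a measure yields an inner model with a measurable cardinal. Hence $0^\sharp$ exists in $M$. This is impossible in a set-generic extension of $L$.

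**On arbitrary sets.** Suppose $m$ is a diffuse measure on $X$ in $N$. The level map $X\to\kappa$ belongs to $N$, and each of its fibres is well-orderable in $N$ by $(\ast)$. By the preceding case, every fibre has measure zero. The image of $m$ is then a diffuse measure on $\kappa$, which is again impossible.

Together with Lemma 3.2, this proves Theorem A. ∎

## 5. Existence without uniqueness

We now omit the mean. Take $M=L[G]$ and $N=N(M,\emptyset)$.

### 5.1. Every field in $N$ has an algebraic closure

We construct one algebraic closure for each $h\in O$, and glue them along the Cayley tree of $\Gamma$. The work lies in ensuring that the elements of the glued field belong to $D$.

Let $K\in N$ be a field, and let $I$ be the set of its monic nonconstant polynomials. For $F\subseteq I$, let $A_F$ be the commutative $K$-algebra generated by symbols $x_{f,i}$, for $f\in F$ and $i<\deg f$, subject to
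$$f(X)=\prod_i(X-x_{f,i}).$$
It is the tensor product of the nonzero finite-dimensional algebras $A_{\{f\}}$. We regard it as a subalgebra of $A=A_I\in N$.

Work in $M$. The compact group $\Sigma_F=\prod_{f\in F}\operatorname{Sym}(\deg f)$ acts on $A_F$ by permuting the generators. The maximal ideals of $A_F$ arise by listing the roots of each $f\in F$ in a fixed algebraic closure. Hence $\Sigma_F$ acts transitively on them. For every maximal ideal $\mathfrak m$ of $A$, the field $A/\mathfrak m$ is an algebraic closure of $K$.

For maximal ideals $\mathfrak m,\mathfrak m'$ of $A$, put
$$C_F(\mathfrak m,\mathfrak m')=\{\sigma\in\Sigma_F:\sigma(\mathfrak m\cap A_F)=\mathfrak m'\cap A_F\}.$$
This is a nonempty closed coset. The restriction maps between these cosets are surjective, because isomorphisms of splitting fields extend to algebraic closures. For finite $F$, transitivity shows that its size $c(F)$ is independent of $\mathfrak m$ and $\mathfrak m'$.

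For $h\in O$, define a maximal ideal $\mathfrak m_h$ greedily. Run through $A$ in the order $<_h$, and accept an element if it generates a proper ideal together with those already accepted. By $(\ast)$, $\mathfrak m_h\cap D_\beta$ depends only on $h|\beta$. For finite $F$, finitely many elements distinguish the maximal ideals of $A_F$. Therefore:

> $(\ast\ast)$ For each finite $F$ there is $\beta<\kappa$ such that $\mathfrak m_h\cap A_F$ depends only on $h|\beta$.

Order each $\operatorname{Sym}(n)$ lexicographically, so that the identity comes first. Let $\sigma(h,h')$ be the lexicographically least member of $C_I(\mathfrak m_h,\mathfrak m_{h'})$, with $I$ ordered by $<_h$. It exists by compactness, and $\sigma(h,h)=1$.

The following argument adapts the construction of continuous sections for profinite groups [Se, I.1.2].

**Lemma 5.1.** *For each $f\in I$ there is $\beta<\kappa$ such that the coordinate $\sigma_f(h,h')$ depends only on $(h|\beta,h'|\beta)$.*

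*Proof.* Let $f\in D_\alpha$. Fix $u\in O_\alpha$, and consider only pairs $(h,h')$ with $h|\alpha=u$. All these $h$ induce the same well-ordering $\prec$ of $I\cap D_\alpha$.

We show by $\prec$-induction that, for each $g\in I\cap D_\alpha$, there is a finite $F^*(g)\subseteq I$ such that $\sigma_g(h,h')$ is determined by the restrictions of $\mathfrak m_h$ and $\mathfrak m_{h'}$ to $A_{F^*(g)}$.

Choose a finite set $F$ of predecessors of $g$ that minimizes the positive integer $c(F\cup\{g\})/c(F)$. This choice does not involve the pair $(h,h')$.

Now fix a pair and write $\sigma=\sigma(h,h')$. For a finite set $F'$ of predecessors of $g$, let
$$V_{F'}=\{v\in\operatorname{Sym}(\deg g):(\sigma{\restriction}F',v)\in C_{F'\cup\{g\}}(\mathfrak m_h,\mathfrak m_{h'})\}.$$
This set has size $c(F'\cup\{g\})/c(F')$. If $F'\supseteq F$, then $V_{F'}\subseteq V_F$, and minimality gives $V_{F'}=V_F$.

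By compactness, $V_F$ is exactly the set of values at $g$ of those members of $C_I(\mathfrak m_h,\mathfrak m_{h'})$ that agree with $\sigma$ before $g$. So $\sigma_g=\min V_F$. We may therefore take
$$F^*(g)=F\cup\{g\}\cup\bigcup_{e\in F}F^*(e).$$

Applying $(\ast\ast)$ to $F^*(f)$ gives a bound for the fixed $u$. Since $|O_\alpha|<\kappa$ and $\kappa$ is regular, a single $\beta\ge\alpha$ works for all $u$. ∎

Join $h$ to $sh$ for each $h\in O$ and each generator $s$. By Lemma 3.1(1), this makes $O$ a tree. Label the edge from $h$ to $sh$ by $\sigma(h,sh)$, and the reverse edge by its inverse. Let $\tau(h,h')$ be the composite of the labels along the path from $h$ to $h'$. Then
$$\tau(h',h'')\tau(h,h')=\tau(h,h''),\qquad \tau(h,h')\mathfrak m_h=\mathfrak m_{h'}.$$

If $\beta$ is as in Lemma 5.1 for $f$, then
$$h|\beta=h'|\beta\quad\Longrightarrow\quad\tau_f(h,h')=1.\tag{2}$$
Indeed, the endpoints of an edge whose generator has index at least $\beta$ have the same restriction to $\beta$. Since $\sigma$ is the identity on the diagonal, the label of that edge is trivial at $f$. Every other edge projects to an edge of the Cayley tree on $O_\beta$, and its label at $f$ depends only on that projected edge. The path from $h$ to $h'$ projects to a closed walk in a tree, so the labels cancel.

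Define an equivalence relation on $O\times A$ by
$$(h,a)\sim(h',a')\iff\tau(h,h')a-a'\in\mathfrak m_{h'}.$$
Its quotient $\Omega$ identifies all the fields $A/\mathfrak m_h$ along coherent $K$-isomorphisms. Thus $\Omega$ is an algebraic closure of $K$, and it is definable from $K$.

Every element of $\Omega$ is the class of some $(G,a)$. Choose $\beta$ satisfying (2) for the finitely many polynomials involved in $a$. Then $(G,a)\sim(h,a)$ whenever $h|\beta=G|\beta$. So this class is definable from $K$, $a$ and $G|\beta$.

We have shown that $\Omega\subseteq D$. The injection of Lemma 3.2 carries $\Omega$, with its operations and its embedding of $K$, to a structure in $N$. Being an algebraic closure of $K$ is absolute between transitive models. Hence $N\models\mathrm{Ex}$.

### 5.2. Uniqueness fails

The subgroup of $\Gamma_{\xi+1}$ consisting of words with even exponent sum in $a_\xi$ has two orbits on $O_{\xi+1}$. Let $Y_\xi$ be the set of these two orbits. The sequence $(Y_\xi)_{\xi<\kappa}$ belongs to $N$.

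Suppose it has a choice function in some $D_\alpha$. Then both members of $Y_\alpha$ are in $D_\alpha$. Write the one containing $G|(\alpha+1)$ as $t(G|\alpha)$, with $t$ definable. The definable set
$$\{h\in O:h|(\alpha+1)\in t(h|\alpha)\}$$
contains $G$. By Lemma 3.1(3), it contains $a_\alpha^jG$ for some odd $j$. But $a_\alpha^j$ fixes $G|\alpha$ and exchanges the two orbits, a contradiction.

So these pairs have no choice function in $N$. Every pair has a unique heap structure, so TP fails. Since Ex holds, Theorem B shows that Un fails. This proves Theorem C. ∎

## 6. Uniqueness without existence

We use a two-step Cohen model in the style of Monro [Mo]. As in the known argument with atoms, the algebraic input is a consequence of the Artin–Schreier theorem: an algebraically closed field has no automorphism of order three.

Force over $L$, with finite conditions, to add Cohen reals $(a_i)_{i<\omega}$ and a function $e:\omega\times\omega\to2$. Put
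$$\mathcal A=\{a_i:i<\omega\},\qquad B_j=\{a_i:e(i,j)=1\},\qquad\mathcal B=\{B_j:j<\omega\}.$$
In this section, *definable* means ordinal definable from $\mathcal A$ and $\mathcal B$ in this extension. Let $N$ be the ZF model of sets hereditarily definable from finitely many members of $\mathcal A\cup\mathcal B$.

A *pattern* for a tuple of distinct members of $\mathcal A\cup\mathcal B$ specifies a finite initial segment of each real in the tuple, and all membership relations between its reals and its sets. We use the usual continuity property:

> $(\dagger)$ A tuple satisfies a given formula, with parameters $\mathcal A$, $\mathcal B$ and ordinals, if and only if it matches a pattern that forces the formula. The relation "this pattern forces the formula" is definable in $L$.

To see this, permute the two index sets. Such permutations fix the names for $\mathcal A$ and $\mathcal B$. They can move all indices outside the tuple away from any given condition. So if a condition forces the formula, its restriction to the tuple does too, and the particular indices of the tuple do not matter.

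**Lemma 6.1.** *If a finite set $Y\subseteq N$ is definable from a tuple $c$, then so is each of its elements.*

*Proof.* Write some member of $Y$ as $t(c,d)$, with $t$ definable and $d$ disjoint from $c$. By $(\dagger)$ and genericity, $t(c,d')\in Y$ for infinitely many pairwise disjoint tuples $d'$. So there are disjoint $d_1,d_2$ with $t(c,d_1)=t(c,d_2)=y\in Y$.

Fix a pattern $\Pi$, matched by $(c,d_1,d_2)$, that forces the first equality. Let $V$ be the set of $d$ such that $(c,d)$ matches the part of $\Pi$ concerning $(c,d_1)$.

For disjoint $d,d'\in V$, genericity provides $d''$ such that both $(c,d,d'')$ and $(c,d',d'')$ match $\Pi$. Hence $t(c,d)=t(c,d')$. Any two members of $V$ are disjoint from a third, so $t(c,\cdot)$ is constantly $y$ on $V$. Thus $y$ is definable from $c$. Remove $y$ and use induction on $|Y|$. ∎

**Lemma 6.2.** *Let $\Omega\in N$ be an algebraically closed field, definable from tuples $\bar a_0$ in $\mathcal A$ and $\bar B_0$ in $\mathcal B$. Then every element of $\Omega$ is definable from $\bar B_0$ and a tuple in $\mathcal A$.*

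*Proof.* Fix a tuple $\bar a$ extending $\bar a_0$. Let $\Omega_{\bar a}$ be the subfield of elements definable from $\bar a$ and finitely many members of $\mathcal B$. It is algebraically closed by Lemma 6.1, and these subfields cover $\Omega$.

Partition $\mathcal B\setminus\bar B_0$ according to which reals of $\bar a$ a set contains. All the classes are infinite. Let $\pi$ be a finitely supported permutation of $\mathcal B$ that fixes $\bar B_0$ and preserves each class. By $(\dagger)$, the rule
$$t(\bar a,\bar B)\mapsto t(\bar a,\pi\bar B),$$
for definable $t$, gives a well-defined automorphism of $\Omega_{\bar a}$. These automorphisms form a group action.

By Artin–Schreier, every 3-cycle within a class acts trivially. Products of these 3-cycles act transitively on the injective tuples with a prescribed sequence of classes. So the value $t(\bar a,\bar B_0,\bar B)\in\Omega_{\bar a}$, for injective $\bar B$ disjoint from $\bar B_0$, depends only on that sequence. It is therefore definable from $\bar a$ and $\bar B_0$. ∎

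**Ex fails.** Suppose $\mathbb Q(x_B:B\in\mathcal B)$ has an algebraic closure in $N$. Choose $\bar a_0,\bar B_0$ defining the closure and the embedding. By Lemma 6.2, every $B\in\mathcal B$ is definable from $\bar B_0$ and a tuple in $\mathcal A$. For $B\notin\bar B_0$, this contradicts $(\dagger)$.

**Un holds.** Let $\Omega_1,\Omega_2\in N$ be algebraic closures of $K$, with all the data definable from $\bar a_0,\bar B_0$. Prefix each $a\in\mathcal A$ by the finite binary string recording its membership in the sets $\bar B_0$, and call the resulting set of reals $\mathcal A'$. In their original enumeration, these reals form a Cohen generic sequence over $L$. So $L(\mathcal A')\subseteq N$ is Cohen's basic model, which satisfies BPI by Halpern and Lévy [HL].

By Lemma 6.2, for some ordinal $\theta$ there are surjections from subsets of $\mathcal A^{<\omega}\times\theta$ onto $\Omega_1$ and $\Omega_2$, definable from $\bar a_0,\bar B_0$. Pull back equality, the field operations, and the identification of the two copies of $K$. By $(\dagger)$, the domains and all these relations belong to $L(\mathcal A')$.

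Taking quotients in $L(\mathcal A')$ gives two algebraic closures of one field. They are isomorphic over that field, because BPI implies Un [Ba]. The surjections belong to $N$, so this gives a $K$-isomorphism $\Omega_1\to\Omega_2$ in $N$. This proves Theorem D. ∎

## References

[Ba] B. Banaschewski, Algebraic closure without choice, *Z. Math. Logik Grundlag. Math.* 38 (1992), 383–385.

[Bl] A. Blass, A model without ultrafilters, *Bull. Acad. Polon. Sci.* 25 (1977), 329–331.

[FSS] H. Friedman, S. Simpson and R. Smith, Countable algebra and set existence axioms, *Ann. Pure Appl. Logic* 25 (1983), 141–181.

[HL] J. D. Halpern and A. Lévy, The Boolean prime ideal theorem does not imply the axiom of choice, *Proc. Sympos. Pure Math.* 13, Part I (1971), 83–134.

[Ho] W. Hodges, Läuchli's algebraic closure of Q, *Math. Proc. Cambridge Philos. Soc.* 79 (1976), 289–297.

[HR] P. Howard and J. E. Rubin, *Consequences of the Axiom of Choice*, Amer. Math. Soc., 1998.

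[J] T. Jech, *Set Theory*, third edition, Springer, 2003.

[Ke] J. L. Kelley, Measures on Boolean algebras, *Pacific J. Math.* 9 (1959), 1165–1177.

[KTV] T. Kátay, L. M. Tóth and Z. Vidnyánszky, The CSP dichotomy, the axiom of choice, and cyclic polymorphisms, preprint, 2023.

[La] H. Läuchli, Auswahlaxiom in der Algebra, *Comment. Math. Helv.* 37 (1962), 1–18.

[Mo] G. P. Monro, Models of ZF with the same sets of sets of ordinals, *Fund. Math.* 80 (1973), 105–110.

[Pi] D. Pincus, Zermelo–Fraenkel consistency results by Fraenkel–Mostowski methods, *J. Symbolic Logic* 37 (1972), 721–743.

[PS] D. Pincus and R. M. Solovay, Definability of measures and ultrafilters, *J. Symbolic Logic* 42 (1977), 179–190.

[Se] J.-P. Serre, *Galois Cohomology*, Springer, 1997.

[So] R. M. Solovay, Real-valued measurable cardinals, *Proc. Sympos. Pure Math.* 13, Part I (1971), 397–428.

[Wa] W. C. Waterhouse, Profinite groups are Galois groups, *Proc. Amer. Math. Soc.* 42 (1974), 639–640.

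[Y] Q. Yuan, Is the statement that every field has an algebraic closure known to be equivalent to the ultrafilter lemma?, MathOverflow, 2010.

[Z1] J. Zapletal, Dynamical ideals and the axiom of choice, arXiv:2404.10612.

[Z2] J. Zapletal, The Boolean prime ideal theorem and Vitali sets, arXiv:2609.17087.
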